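\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[english]{babel}
\swapnumbers

\newtheoremstyle{thmstyle}{}{}{\itshape}{}{\scshape}{.}{ }{}
\newtheoremstyle{defstyle}{}{}{\upshape}{}{\scshape}{.}{ }{}
\theoremstyle{thmstyle}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{defstyle}
\newtheorem{defi}[lemma]{Definition}
\newtheorem*{rem*}{Remark}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\P{{\bf P}}
\def\V{\mathscr{V}}
\def\GL{\mathrm{GL}}
\def\Aff{\mathrm{Aff}}
\def\Aut{\mathrm{Aut}}
\def\Int{\mathrm{Int}}
\def\Ad{\mathrm{Ad}}
\def\gs{\mathfrak{s}}
\def\se{\subseteq}
\def\p{\partial}
\def\ro{\varrho}
\def\fhi{\varphi}
\def\epsi{\varepsilon}
\def\wt{\widetilde}
\def\bY{\overline{Y}}

\begin{document}

\title[Cocycle superrigidity without integrability]{Cocycle superrigidity without integrability\\ and evanescence in measure}
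\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove superrigidity for all measurable cocycles from irreducible actions of higher rank semi-simple Lie groups to real algebraic groups. Neither Zariski-density nor integrability is assumed. In particular, for a simple group of higher rank the algebraic hull of every cocycle is reductive. We also show that Popa's cocycle superrigidity theorem for Bernoulli actions of product groups holds for all Lie group targets with finitely many components. Both results come from a version in measure of the evanescence argument behind Monod's splitting theorem.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Superrigidity}
Around 1980, Zimmer extended Margulis' superrigidity theorem from homomorphisms to cocycles. His theorem is at the root of orbit equivalence rigidity and of the study of lattice actions on manifolds.

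We use the following setting. \textbf{(i)}~$G=\mathbf{G}(\R)$, where $\mathbf{G}$ is a connected, simply connected semi-simple $\R$-group; $G$ has no compact factor and has real rank at least two. \textbf{(ii)}~$G$ acts on a standard probability space $(X,\mu)$, preserving $\mu$. The action is \emph{irreducible}, that is, each simple factor of $G$ is ergodic. For $G$ simple this is just ergodicity. \textbf{(iii)}~A \emph{real algebraic group} is the group of real points of a linear algebraic $\R$-group. Zimmer's theorem is then the following~\cite[5.2.5]{Zimmer84}.

\begin{thm}[Zimmer]
\label{thm_Zimmer}
Let $X$ be an irreducible $G$-space and $\mathbf{H}$ a connected adjoint $\R$-simple group such that $H=\mathbf{H}(\R)$ is not compact. Every Zariski-dense cocycle $G\times X\to H$ is cohomologous to a continuous homomorphism.
\end{thm}

A cocycle with values in, say, $\GL_n(\R)$ is Zariski-dense in its algebraic hull, but nothing is known about that hull in advance. The obstacle is its unipotent radical, on which Theorem~\ref{thm_Zimmer} gives no information. When all factors of $G$ have higher rank, Zimmer~\cite{Zimmer90} proved that the hull is reductive for cocycles coming from bundles over compact spaces. Fisher and Margulis~\cite{Fisher-Margulis} obtained a full superrigidity statement for cocycles $\alpha$ such that $\sup_{g\in K}\log^+\|\alpha(g,\cdot)\|$ is integrable for all compact $K\se G$. These proofs rest on the multiplicative ergodic theorem.

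A measurable cocycle, for instance one arising from an orbit equivalence, comes with no such bound. To our knowledge it has remained open whether the bound is needed. We show that it is not, in the full setting of Theorem~\ref{thm_Zimmer}.

\begin{thm}
\label{thm_main}
Let $X$ be an irreducible $G$-space and $H$ any real algebraic group. Every measurable cocycle $\alpha:G\times X\to H$ is cohomologous to a cocycle of the form
$$(g,x)\longmapsto \pi(g)\,c(g,x),$$
where $\pi:G\to H$ is a continuous homomorphism and $c$ is a cocycle with values in an amenable closed subgroup $C<H$ centralizing $\pi(G)$.
\end{thm}

\begin{cor}
\label{cor_T}
If $G$ has Kazhdan's property~(T), \emph{e.g.} if $G$ is simple, then $C$ can be taken compact. In particular, the algebraic hull of $\alpha$ is reductive.
\end{cor}

The passage to lattices needs no control on the cusps:

\begin{cor}
\label{cor_lattice}
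Let $\Gamma<G$ be a lattice, uniform or not, and $\Omega$ a probability measure-preserving $\Gamma$-space whose induced $G$-space is irreducible. Every measurable cocycle from $\Gamma\times\Omega$ to a real algebraic group is cohomologous to $\pi|_\Gamma\cdot c$, with $\pi$ and $C$ as in Theorem~\ref{thm_main} and Corollary~\ref{cor_T}.
\end{cor}

\subsection{Bernoulli actions}
Popa discovered a second kind of cocycle superrigidity, in which the target is not algebraic. A Polish group is of \emph{finite type} if it embeds as a closed subgroup of the unitary group of a separable finite von Neumann algebra. Countable groups, compact metrizable groups and $\R^d$ are examples.

\begin{thm}[Popa~\cite{Popa07},\cite{Popa08}]
\label{thm_Popa}
Let $\Gamma$ be an infinite countable Kazhdan group, or a product $\Gamma_1\times\Gamma_2$ of countable groups with $\Gamma_1$ non-amenable and $\Gamma_2$ infinite. Every cocycle from a Bernoulli action of $\Gamma$ to a group of finite type is cohomologous to a homomorphism.
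\end{thm}

The proofs use a bi-invariant metric on the target. They therefore do not apply to $\mathrm{SL}_2(\R)$, to the affine group of the line or to the Heisenberg group. For products, we obtain these targets and many more:

\begin{thm}
\label{thm_Bernoulli}
Let $\Gamma=\Gamma_1\times\Gamma_2$ be countable with $\Gamma_1$ non-amenable and $\Gamma_2$ infinite. Let $H$ be any Lie group with finitely many connected components. Every measurable cocycle from a Bernoulli action of $\Gamma$ to $H$ is cohomologous to a homomorphism.
\end{thm}

\begin{rem*}
Corollary~\ref{cor_lattice} and Theorem~\ref{thm_Popa} give the same conclusion, for real algebraic $H$, when $\Gamma$ is a lattice in a simple group $G$ as above. We make no claim for general Kazhdan groups.
\end{rem*}

\subsection{Evanescence}
Let $Y$ be a Euclidean space or a symmetric space of non-compact type, with a base-point $o$. A cocycle $\alpha$ of a group $\Lambda$ with values in transformations of $Y$ makes $\Lambda$ act on the space $L^0(X,Y)$ of \emph{sections}, \emph{i.e.} of measurable maps $X\to Y$, by
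$$(gf)(gx)=\alpha(g,x)f(x).$$
A family of real functions $h$ is \emph{tight} if $\sup_h\mu\{|h|>r\}\to0$ as $r\to\infty$. A family of sections $f$ is tight if the functions $d(f,o)$ are so. The following is Monod's notion of evanescence~\cite{Monod06} with tightness in place of boundedness.

\begin{defi}
The action is \emph{evanescent in measure} if there is a non-tight sequence of sections $f_n$ such that the sequence $d(sf_n,f_n)$ is tight for each $s\in\Lambda$.
\end{defi}

As in Monod's splitting theorem, a group that does not act evanescently severely restricts whatever commutes with it. Our main tool is an instance of this principle.

\begin{thm}
\label{thm_commuting}
Let $\ro:\Lambda\to\GL(V)$ be a finite-dimensional real representation preserving no probability measure on the projective space $\P(V)$. Let $\Lambda\times\Z$ act on $(X,\mu)$, preserving $\mu$, with both factors ergodic. Consider a cocycle of $\Lambda\times\Z$ with values in the affine group $\Aff(V)$. Assume that its linear part at $g=(s,n)$ is $\chi(g,x)\ro(s)$, where $\chi$ is a cocycle with values in $\R_{>0}$.

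Then $\Z$ fixes a section.
\end{thm}

\begin{rem*}
Without $\Lambda$ this fails even for an expanding linear part. Let $T$ be an aperiodic ergodic transformation. The equation $f\circ T-2f=b$ can be solved when $\log^+|b|$ is integrable, but not for all measurable $b$. Indeed the operator $f\mapsto f\circ T-2f$ is injective on $L^0$, and Rokhlin towers show that its inverse is not continuous. This is why Lyapunov exponents cannot be used here.
\end{rem*}

From Theorem~\ref{thm_commuting} we deduce the vanishing theorem that disposes of unipotent radicals.

\begin{thm}
\label{thm_vanishing}
Let $X$ be an irreducible $G$-space, $\ro:G\to\GL(V)$ a continuous finite-dimensional real representation without non-zero fixed vectors and $\chi:G\times X\to\R_{>0}$ a cocycle. Every measurable cocycle $G\times X\to\Aff(V)$ with linear part $\chi\ro$ has a $G$-fixed section.
\end{thm}

\subsection{Comments}
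We treat only real groups and keep Zimmer's irreducibility hypothesis. The results of~\cite{Fisher-Margulis} for integrable cocycles also cover other local fields, and reducible actions when all factors have higher rank.

\medskip

\textbf{Related results.~}For groups with rank one factors, H.~Lee~\cite{Lee} proved a dynamical cocycle superrigidity theorem, again under an integrability hypothesis; see the introduction of~\cite{RHW} for a recent overview. Cocycles of product groups with algebraic targets are studied by Furman--Monod~\cite{Furman-Monod}, and lattices in products by Bader--Furman~\cite{Bader-Furman}. We claim no novelty for the case of Zariski-dense cocycles into simple groups (Lemma~\ref{lemma_simple}). For variants of Theorem~\ref{thm_Popa}, see~\cite{Furman07} and~\cite[\S6]{Novac-Vaes}.

\medskip

\textbf{Sources of the method.~}The strategy is taken from~\cite{Monod06}. One passes to a space of sections, observes that an orbit of one factor is an evanescent set for the other, and concludes by ergodicity. That paper works in $L^2$, and Shalom~\cite{Shalom00} had treated the unitary case. Working in $L^0$ costs us the CAT(0) metric on sections, and we replace it by limits of graphs. The use of invariant measures on projective spaces is Furstenberg's~\cite{Furstenberg}. Lemma~\ref{lemma_tight} is a form of a theorem of Moore--Schmidt~\cite{Moore-Schmidt}. Propagation along centralizers goes back to Margulis and Zimmer, and the doubling argument of Lemma~\ref{lemma_double} to Popa~\cite{Popa07}.

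\section{The Argument in Brief}

\subsection{Commuting groups}
Suppose that $a$ commutes with $\Lambda$ and let $f$ be a section. For $s\in\Lambda$, the pair $(sa^nf,a^nf)$ is the image of $(sf,f)$ under $a^n$. If $a$ does not expand distances, the $\Lambda$-displacements of the sections $a^nf$ are therefore tight.

If these sections escape to infinity on a set of definite measure, their graphs accumulate on a $\Lambda$-invariant measure at infinity. When no such measure exists, the orbit of $f$ is tight and $a$ has a fixed section. If instead $a^n$ contracts on a set of definite measure, the graphs accumulate on a section fixed by $\Lambda$. No rate of growth or decay enters the argument.

\subsection{Higher rank}
Each root of $G$ gives a subgroup $L$ locally isomorphic to $\mathrm{SL}_2(\R)$. Since the rank is at least two, $L$ commutes with some non-trivial element of the split torus $A$. The above argument trivializes a cocycle on that element, in the part of $V$ where $L$ has no fixed vector. These parts together detect all of $V$. Ergodicity then propagates the information to $A$, from $A$ to the root groups, and so to $G$.

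\section{Limits of Sections}

\subsection{}
All actions on $(X,\mu)$ preserve $\mu$. Cocycles are measurable and satisfy $\alpha(gh,x)=\alpha(g,hx)\alpha(h,x)$ for all $g,h$ and a.e.~$x$. The cocycles cohomologous to $\alpha$ are those of the form $\fhi(gx)\alpha(g,x)\fhi(x)^{-1}$.

A cocycle into $H$ is cohomologous to one into a closed subgroup $L$ if and only if it fixes a section $X\to H/L$. For an ergodic action and $H$ real algebraic, there is a minimal such algebraic subgroup, unique up to conjugation~\cite[9.2.1]{Zimmer84}. It is the \emph{algebraic hull}, and the cocycle is \emph{Zariski-dense} if the hull is $H$. Zariski-density passes to algebraic quotients.

\subsection{}
Let $K$ be a compact metrizable space. We say that measurable maps $k_n:X\to K$ \emph{converge} to a probability measure $\nu$ on $X\times K$ if
$$\int_X\Phi(x,k_n(x))\,d\mu(x)\longrightarrow\int\Phi\,d\nu$$
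for all bounded $\Phi$ measurable in $x$ and continuous in the second variable. The limit projects to $\mu$. Every sequence has a convergent subsequence, by weak-* compactness in the dual of $L^1(X,C(K))$. If $s$ acts on $X\times K$ through a cocycle of homeomorphisms, then $k_n\to\nu$ implies $sk_n\to s_*\nu$.

\subsection{}
Let $Y$ be as in the introduction and let $\bY=Y\sqcup\p Y$ be its visual compactification. Two sequences of $Y$ at bounded distance from each other have the same limit as soon as one of them converges in $\p Y$. We consider cocycles with values in the isometries of $Y$ or, if $Y$ is Euclidean, in its affine group. In both cases $\Lambda$ acts on $X\times\bY$.

\begin{lemma}
\label{lemma_limit}
(i)~If the action is evanescent in measure, then there is a non-zero $\Lambda$-invariant measure on $X\times\p Y$ whose projection to $X$ is at most $\mu$.

\noindent
(ii)~Let $f_n$ be sections and $t_n:X\to\R$ measurable functions with $\mu\{t_n<-n\}\geq\delta>0$. Assume that for each $s\in\Lambda$ the sequences $t_n\circ s-t_n$ and $e^{-t_n}d(sf_n,f_n)$ are tight. Then there is a non-zero $\Lambda$-invariant measure on $X\times\bY$ whose projection to $X$ is at most $\mu$.
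\end{lemma}

\begin{proof}
In case~(i), take an evanescent sequence with $\mu\{d(f_n,o)>n\}\geq\delta>0$ and set $t_n=0$. Let $K=\bY\times[-\infty,\infty]$, with the trivial cocycle on the second factor. After extraction, $k_n=(f_n,t_n)$ converges to some $\nu$. Define $K_0\se K$ by the condition $y\in\p Y$ in case~(i) and by $t=-\infty$ in case~(ii). Then $\nu(X\times K_0)\geq\delta$.

Fix $s\in\Lambda$. After a further extraction, $(k_n,sk_n)$ converges to a measure $\eta$ on $X\times K\times K$ with projections $\nu$ and $s_*\nu$. Let $Z_r\se K\times K$ be the closure of the set of pairs $((y,t),(y',t'))$ with $y,y'\in Y$ and $t,t'\in\R$ such that
$$|t-t'|\leq r,\kern1cm d(y,y')\leq re^t.$$
The tightness assumptions imply $\eta(X\times Z_r)\to1$ as $r\to\infty$. In case~(i) we have moreover $t=t'=0$ almost surely.

It follows in both cases that, $\eta$-almost surely, one of the two points lies in $K_0$ if and only if the other does, and that they then coincide. Thus $\nu$ and $s_*\nu$ agree on $X\times K_0$. The image of $\nu|_{X\times K_0}$ in $X\times\bY$ is the required measure.
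\end{proof}

\begin{lemma}
\label{lemma_tight}
Suppose that $\Lambda$ is ergodic and that the cocycle takes values in isometries of $Y$. If the orbit of a section $f$ is tight, then $\Lambda$ fixes a section.
\end{lemma}

\begin{proof}
Choose $r$ with $\mu\{d(gf,f)\leq r\}\geq1/2$ for all $g\in\Lambda$. Consider the unitary representation on $L^2(X\times Y)$, where $Y$ carries its Riemannian volume. Let $\xi$ be the indicator of $\{(x,y):d(y,f(x))\leq r+1\}$. Then $\langle g\xi,\xi\rangle$ is at least half the volume of a unit ball for all $g$. The element $\xi_0$ of least norm in the closed convex hull of $\Lambda\xi$ is therefore non-zero, and it is invariant.

The measures $m_x=|\xi_0(x,\cdot)|^2\,\mathrm{vol}$ on $Y$ are finite and equivariant. They are non-zero a.e.\ by ergodicity. The function
$$y\longmapsto\int_Y\Big(\sqrt{1+d(y,z)^2}-\sqrt{1+d(o,z)^2}\Big)\,dm_x(z)$$
is proper and strictly convex, and a change of $o$ only adds a constant to it. Its unique minimum point defines a fixed section.
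\end{proof}

\subsection{}
We shall also use two elementary facts about linear actions.

\begin{lemma}
\label{lemma_linear}
Let $W$ be a finite-dimensional real vector space.

\noindent
(i)~A subgroup of $\GL(W)$ preserving a probability measure on $W$ is bounded on the span of the support.

\noindent
(ii)~A connected semi-simple subgroup of $\GL(W)$ without compact factors and without non-zero fixed vectors preserves no probability measure on $\P(W)$.
\end{lemma}

\begin{proof}
(i)~We may assume that the support spans $W$. If $\|g_n\|\to\infty$, we may assume $g_n/\|g_n\|\to T\neq0$. Then $g_nw\to\infty$ for all $w\notin\ker T$, a set of positive measure. This contradicts invariance.

(ii)~If $u$ is unipotent, then for every line $\ell$ the sequence $u^n\ell$ converges to a line of $u$-fixed vectors. A $u$-invariant measure is thus carried by such lines. The group is generated by unipotents, so finitely many of them have no common fixed vector.
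\end{proof}

\section{Commuting Affine Actions}

\subsection{}
We begin with the consequences of Lemma~\ref{lemma_limit} for affine cocycles.

\begin{prop}
\label{prop_affine}
Consider a cocycle $\Lambda\times X\to\Aff(V)$ with linear part $\chi(s,x)\ro(s)$, where $\chi>0$ and the representation $\ro$ preserves no probability measure on $\P(V)$. Then:

\noindent
(i)~The action is not evanescent in measure.

\noindent
(ii)~There is at most one $\Lambda$-fixed section.

\noindent
(iii)~If $\Lambda$ is ergodic and there are $f_n,t_n$ as in Lemma~\ref{lemma_limit}(ii), then $\Lambda$ fixes a section.
\end{prop}

\begin{proof}
A non-zero finite invariant measure on $X\times\p V$ would project to a $\ro$-invariant measure on $\P(V)$. This gives~(i).

For~(ii), let $f,f'$ be fixed. The set $\{f\neq f'\}$ is invariant, and on it the line spanned by $f-f'$ is a $\ro$-equivariant map to $\P(V)$. Hence this set is null.

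For~(iii), let $\nu$ be the measure given by Lemma~\ref{lemma_limit}(ii). It vanishes on $X\times\p V$, and by ergodicity its projection to $X$ is a multiple of $\mu$. After normalization, $\nu=\int\nu_x\,d\mu(x)$ for probability measures $\nu_x$ on $V$. The measure $\int\nu_x\otimes\nu_x\,d\mu(x)$ on $X\times V\times V$ is invariant. Over this new probability space, the two coordinates in $V$ are fixed sections. They coincide by~(ii), so $\nu_x$ is a point mass for a.e.~$x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_commuting}]
Let $a$ generate $\Z$ and let $f$ be any section. For $n\in\Z$ set
$$f_n=a^nf,\kern1cm t_n(x)=\log\chi(a^n,a^{-n}x).$$
Every $s\in\Lambda$ commutes with $a$, so
\begin{equation}
\label{eq_commute}
\begin{aligned}
d(sf_n,f_n)&=e^{t_n}\cdot d(sf,f)\circ a^{-n},\\
t_n(sx)-t_n(x)&=\log\chi(s,x)-\log\chi(s,a^{-n}x).
\end{aligned}
\end{equation}
Since $a$ preserves $\mu$, the families $e^{-t_n}d(sf_n,f_n)$ and $t_n\circ s-t_n$ are tight.

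Suppose first that $\{t_n\}$ is not tight. As $t_{-n}=-t_n\circ a^n$, there are $\delta>0$ and integers $n_k$ with $\mu\{t_{n_k}<-k\}\geq\delta$. By Proposition~\ref{prop_affine}, $\Lambda$ fixes a unique section. By uniqueness, $a$ fixes it too.

Suppose now that $\{t_n\}$ is tight. Apply Lemma~\ref{lemma_tight} to $\log\chi|_\Z$, viewed as a cocycle of translations of $\R$. We obtain $h$ with $h(ax)=h(x)+\log\chi(a,x)$. Conjugating the affine cocycle by the homotheties $e^{-h(x)}$ preserves our hypotheses and reduces us to $\chi(a,\cdot)=1$. Now $a$ acts by isometries, and~\eqref{eq_commute} shows that $d(sf_n,f_n)$ is tight for all $s$. By Proposition~\ref{prop_affine}(i), the orbit $\{f_n\}$ is tight. We conclude with Lemma~\ref{lemma_tight}.
\end{proof}

\subsection{}
We turn to Theorem~\ref{thm_vanishing}. Write $\V=L^0(X,V)$. In this subsection and the next, $gF$ denotes the \emph{linear} action given by $\chi\ro$. The affine action is then $F\mapsto gF+b(g)$, where $b(gh)=b(g)+gb(h)$. For commuting $g,h$ this implies
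\begin{equation}
\label{eq_gh}
(g-1)b(h)=(h-1)b(g).
\end{equation}

The Lie group $G$ is connected. Let $A$ be the identity component of a maximal $\R$-split torus, and let $\mathfrak g_\beta$ be the restricted root spaces. We use the following standard facts.
\begin{itemize}
\item $\ro(A)$ is diagonalizable with positive eigenvalues.
\item The sets $\exp\mathfrak g_\beta$ generate $G$.
\item For each root $\beta$ there is $a\neq1$ in $A$ centralizing $\mathfrak g_{\beta}$ and $\mathfrak g_{-\beta}$. This is where the rank is used.
\item Every closed non-compact subgroup of $G$ is ergodic on $X$. This is Moore's theorem~\cite[2.2.15]{Zimmer84}.
\end{itemize}

If $\chi$ is a coboundary, we rescale so that $\chi=1$ and let $\V_0\se\V$ be the space of constant sections. Otherwise we set $\V_0=0$. In both cases $\V_0$ is $G$-invariant.

\begin{lemma}
\label{lemma_V0}
Let $a\neq1$ be in $A$ and $F\in\V$. If $(a-1)F\in\V_0$, then $F\in\V_0$.
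\end{lemma}

\begin{proof}
We may assume that $F$ takes values in an eigenspace of $\ro(a)$, with eigenvalue $\lambda>0$.

Suppose $\chi=1$ and $(a-1)F=v\in V$. If $\lambda\neq1$, then $F'=F-v/(\lambda-1)$ satisfies $|F'|\circ a=\lambda|F'|$. Hence $F'=0$ by Poincar\'e recurrence. If $\lambda=1$, then $a^nF=F+nv$ has the same law as $F$ for all $n$. Hence $v=0$, and $F$ is constant by ergodicity.

Suppose that $\chi$ is not a coboundary and that $aF=F\neq0$. By ergodicity $F$ vanishes almost nowhere. The cocycle $\chi'(g,x)=\chi(g,x)|F(x)|/|F(gx)|$ satisfies $\chi'(a,\cdot)=1/\lambda$. The elements $h$ for which $\chi'(h,\cdot)$ is constant form a subgroup. If $h$ is such an element and $g$ commutes with $h$, then $\chi'(g,\cdot)$ is $h$-invariant. By ergodicity, the subgroup therefore contains $A$, then every $\exp\mathfrak g_\beta$, and so equals $G$. Thus $\chi'$ is a homomorphism. It is trivial because $G$ is perfect, a contradiction.
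\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{thm_vanishing}]
Fix a Cartan involution $\theta$ inverting $A$. For a root $\beta$ and a non-zero $\xi\in\mathfrak g_\beta$, the vectors $\xi$ and $\theta\xi$ generate a copy of $\mathfrak{sl}_2(\R)$. Let $L<G$ be the corresponding subgroup; it is normalized by $A$. Decompose $V=V^L\oplus V_L$, where $V^L$ is the fixed subspace and $V_L$ is its $L$-invariant complement. The projection $p_L:V\to V_L$ commutes with $L$ and with $A$.

Choose $a\neq1$ in $A$ centralizing $L$. Each eigenspace $E$ of $\ro(a)$ in $V_L$ is $L$-invariant. By Lemma~\ref{lemma_linear}(ii), $L$ preserves no probability measure on $\P(E)$. We can thus apply Theorem~\ref{thm_commuting} to the $E$-component of the affine action of $L\times\langle a\rangle$, absorbing the eigenvalue into $\chi$. Summing over $E$, we find $F_L\in L^0(X,V_L)$ such that the cocycle
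$$b_L(a')=p_Lb(a')+(a'-1)F_L\kern1cm(a'\in A)$$
vanishes at $a$. By~\eqref{eq_gh} and Lemma~\ref{lemma_V0}, it follows that $b_L(A)\se\V_0$.

The groups $L$ generate $G$, and $V^G=0$. Hence there are $L_1,\dots,L_m$ such that $(p_{L_1},\dots,p_{L_m}):V\to V^m$ is injective. As $A$ is diagonalizable, this map has an $A$-equivariant left inverse $q$. With $F=q(F_{L_1},\dots,F_{L_m})$ we get
$$b(a')+(a'-1)F=q\big(b_{L_1}(a'),\dots,b_{L_m}(a')\big)\in\V_0\kern1cm(a'\in A).$$
Taking $F$ as the new origin, we may assume $b(A)\se\V_0$.

Let $g\in\exp\mathfrak g_\beta$ and let $a\neq1$ in $A$ commute with $g$. Then $(a-1)b(g)=(g-1)b(a)$ lies in $\V_0$, so $b(g)\in\V_0$ by Lemma~\ref{lemma_V0}. Therefore $b(G)\se\V_0$.

If $\V_0=0$ we are done. Otherwise $b$ is a measurable, hence continuous, cocycle $G\to V$. It is a coboundary, by complete reducibility of the associated representation on $V\oplus\R$.
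\end{proof}

\section{Superrigidity in Higher Rank}

\subsection{}
We shall pass twice to a compact extension, so we first check that irreducibility is preserved.

\begin{lemma}
\label{lemma_irred}
Let $X$ be an irreducible $G$-space and $\kappa$ a cocycle into a compact metrizable group $K$. If the skew product $X\times_\kappa K$ is ergodic, then it is irreducible.
\end{lemma}

\begin{proof}
By the Peter--Weyl theorem, $L^2(X\times_\kappa K)$ is a sum of $G$-spaces $L^2(X,W)$, where $W$ is a finite-dimensional unitary $K$-module. Let $G_1$ be a simple factor of $G$. Pointwise inner products of $G_1$-fixed sections are constant, so these sections form a space of dimension at most $\dim W$. This space is $G$-invariant, and $G$ has no non-trivial finite-dimensional unitary representation. Thus every $G_1$-invariant function is $G$-invariant.
\end{proof}

\subsection{}
\label{sec_Levi}
Let $\alpha$ be as in Theorem~\ref{thm_main}. We replace $H$ by the algebraic hull and choose a Levi decomposition $H=M\ltimes U$, with $U$ the unipotent radical. We use the following notation.
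\begin{itemize}
\item $\gs$ is the sum of the non-compact simple ideals of the Lie algebra of $M$, and $S$ is the corresponding connected subgroup.
\item $B$ is the centralizer of $\gs$ in $M$.
\item $D\cong\R^d$ is the identity component of the maximal $\R$-split central torus of the Zariski-connected component of $M$.
\end{itemize}
The groups $S$, $B$ and $D$ are normal in $M$. Moreover $D<B$ and $B/D$ is compact. The first step is a routine consequence of Zimmer's theorem.

\begin{prop}
\label{prop_reductive}
After replacing $\alpha$ by a cohomologous cocycle, its $M$-component is $\pi(g)\kappa(g,x)$, where $\pi:G\to S$ is a continuous surjective homomorphism and $\kappa$ is a cocycle into $B$.
\end{prop}

\begin{proof}
Let $\bar\alpha$ be the image of $\alpha$ under $H\to M\to\Aut(\gs)$. Let $H^0$ be the Zariski-connected component of $H$. The finite extension $X'=X\times_\alpha H/H^0$ is ergodic, and the hull of $\alpha$ over $X'$ is $H^0$~\cite[9.2.6]{Zimmer84}. By Lemma~\ref{lemma_irred}, Theorem~\ref{thm_Zimmer} applies over $X'$ to each simple ideal of $\gs$. We obtain $\fhi:X'\to\Aut(\gs)$ and a continuous homomorphism $\bar\pi$ from $G$ to the identity component $\Int(\gs)$ such that
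$$\fhi(gx')\,\bar\alpha(g,x)\,\fhi(x')^{-1}=\bar\pi(g)\kern1cm(x'\text{ above }x).$$
The image of $\bar\pi$ is semi-simple and, by Zariski-density, of full dimension. Hence it is $\Int(\gs)$.

On the fibred product $X'\times_XX'$, the map $\psi(x',x'')=\fhi(x')\fhi(x'')^{-1}$ is equivariant for conjugation by $\bar\pi(G)$. Apply Lemma~\ref{lemma_linear}(i) to its law in $\mathrm{End}(\gs)$. Since bounded representations of $G$ are trivial, $\psi$ commutes with $\Int(\gs)$, and so $\psi=1$. Therefore $\fhi$ descends to $X$.

The image $J$ of $M$ in $\Aut(\gs)$ contains the normal subgroup $\Int(\gs)$. Hence the coset $\fhi(x)J$ is $G$-invariant, and thus constant. After multiplying $\fhi$ on the left by a constant and conjugating $\bar\pi$ accordingly, we may assume that $\fhi$ ranges in $J$. We lift $\fhi$ to $M$. As $\mathbf G$ is simply connected, $\bar\pi$ lifts to a surjection $\pi:G\to S$. The claim follows because $B$ is the kernel of $M\to\Aut(\gs)$.
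\end{proof}

\subsection{}
We can now deal with the unipotent radical.

\begin{prop}
\label{prop_centralizes}
The group $S$ centralizes $U$.
\end{prop}

\begin{proof}
Suppose not. By complete reducibility, $S$ acts non-trivially on the vector space $U/[U,U]$. Let $V\neq0$ be the quotient of that space by its $S$-fixed subspace, so that $V^S=0$. The group $H$ acts affinely on $V$, with $M$ acting linearly and $U$ acting transitively by translations. The stabilizer of a point is a proper algebraic subgroup of $H$. To contradict Zariski-density, it suffices to find a fixed section $X\to V$.

Consider the image of $\kappa$ in the compact group $B/D$. It is cohomologous to a cocycle into a closed subgroup $K$ such that the skew product $\wt X=X\times K$ is ergodic~\cite{Zimmer76}. Over $\wt X$ this image is a coboundary. Thus, over $\wt X$, we can conjugate by a $B$-valued function so that $\kappa$ takes values in $D$. This does not affect $\pi$.

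The weight spaces of $D$ in $V$ are $S$-invariant. On each of them, the linear part of the cocycle now has the form $\chi\ro$ considered in Theorem~\ref{thm_vanishing}. Since $\wt X$ is irreducible by Lemma~\ref{lemma_irred}, that theorem applies. Undoing the conjugation, we get a section $f:\wt X\to V$ fixed by the original cocycle.

Over $\wt X\times_X\wt X$, the two pull-backs of $f$ are fixed sections of the same cocycle. Repeat the above conjugation, using the first coordinate. Lemma~\ref{lemma_linear}(ii) and Proposition~\ref{prop_affine}(ii), applied to each weight space, show that the two pull-backs coincide. Thus $f$ descends to $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main} and Corollary~\ref{cor_T}]
The closed subgroup $C=B\ltimes U$ is amenable. It centralizes $S=\pi(G)$ by Proposition~\ref{prop_centralizes}. By Proposition~\ref{prop_reductive}, $c(g,x)=\pi(g)^{-1}\alpha(g,x)$ takes values in $C$, and it is then a cocycle.

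If $G$ has property~(T), every cocycle from an ergodic probability $G$-space to an amenable group is cohomologous to one into a compact subgroup~\cite[9.1.1]{Zimmer84}. Conjugating $c$ within $C$ leaves $\pi$ unchanged. Finally, the product of $S$ with a compact group centralizing it has reductive Zariski closure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_lattice}]
Let $\alpha:\Gamma\times\Omega\to H$ be the cocycle. Let $\Gamma$ act on $G\times\Omega\times H$ by
$$\gamma(g,\omega,h)=(g\gamma^{-1},\gamma\omega,\alpha(\gamma,\omega)h).$$
The quotient is a measurable principal $H$-bundle over the induced space, and $G$ acts on it by left translations. Theorem~\ref{thm_main} provides a trivialization of this bundle, that is, a map $\fhi:G\times\Omega\to H$, such that
$$\fhi(g\gamma^{-1},\gamma\omega)\alpha(\gamma,\omega)=\fhi(g,\omega),\kern1cm \fhi(g'g,\omega)\in\pi(g')\,C\,\fhi(g,\omega).$$
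By the second relation and Fubini's theorem, the coset $C\pi(g)^{-1}\fhi(g,\omega)$ is essentially independent of $g$. Write it as $C\fhi_0(\omega)$. The first relation now reads $\fhi_0(\gamma\omega)\alpha(\gamma,\omega)\fhi_0(\omega)^{-1}\in\pi(\gamma)C$.
\end{proof}

\section{Bernoulli Actions of Products}

\subsection{}
Throughout this section, $\Gamma=\Gamma_1\times\Gamma_2$ is as in Theorem~\ref{thm_Bernoulli} and $X$ is a Bernoulli $\Gamma$-space. The powers of $X$ are Bernoulli, and so are the restrictions to infinite subgroups. We call a cocycle \emph{rigid} if it is cohomologous to a homomorphism.

\begin{lemma}
\label{lemma_mixing}
Let $\Lambda<\Gamma$ be infinite.

\noindent
(i)~Every $\Lambda$-equivariant measurable map from $X$ to a separable metric space with an isometric $\Lambda$-action is constant. The same holds for maps to a finite-dimensional vector space with an affine $\Lambda$-action.

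\noindent
(ii)~Suppose $\Lambda$ is normal. If $\alpha:\Gamma\times X\to\GL_n(\R)$ restricts to a homomorphism on $\Lambda$, then $\alpha$ is a homomorphism.
\end{lemma}

\begin{proof}
(i)~In the isometric case, $d(f(x),f(y))$ is invariant on $X\times X$ and hence constant. By separability it is zero. An affine action is linear in one more dimension, and Lemma~\ref{lemma_linear}(i) reduces it to the isometric case.

(ii)~Let $\vartheta=\alpha|_\Lambda$. For $\gamma\in\Gamma$ and $s\in\Lambda$ we have $\alpha(\gamma,sx)=\vartheta(\gamma s\gamma^{-1})\alpha(\gamma,x)\vartheta(s)^{-1}$. Now apply~(i).
\end{proof}

We note a consequence of~(i). Suppose that a cocycle into a finite index subgroup $J<H$ is rigid in $H$, through a function $\fhi$. Then the coset $\fhi(x)J$ is constant, so the cocycle is rigid in $J$.

\begin{lemma}
\label{lemma_double}
Let $\Lambda<\Gamma$ be infinite and let $\alpha$ be a cocycle of $\Lambda$ into a Lie group. Suppose that $\alpha$ is a homomorphism modulo a closed normal subgroup $N$. Suppose also that $N$ is a vector group, or a torus on which the resulting $\Lambda$-action has finite image. Writing $N$ additively, consider the twisted cocycle
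$$\hat b(s,x,y)=\alpha(s,x)\alpha(s,y)^{-1}\in N$$
over $X\times X$. Assume that $\hat b(s,x,y)=F(sx,sy)-sF(x,y)+b_0(s)$ for some $F:X\times X\to N$ and $b_0:\Lambda\to N$. Then $\alpha$ is rigid, through an $N$-valued function.
\end{lemma}

\begin{proof}
We have $\hat b(s,x,y)+\hat b(s,y,z)=\hat b(s,x,z)$. Hence the map $\Phi=F(x,y)+F(y,z)-F(x,z)$ on $X^3$ satisfies $\Phi\circ s=s\Phi-b_0(s)$. By Lemma~\ref{lemma_mixing}(i) it is constant. Fixing a generic $z$, we get $F(x,y)=f(x)-f(y)+\Phi$ for some $f:X\to N$. The cocycle $\alpha'(s,x)=f(sx)^{-1}\alpha(s,x)f(x)$ then satisfies
$$\alpha'(s,x)\alpha'(s,y)^{-1}=\Phi-s\Phi+b_0(s)=0.\qedhere$$
\end{proof}

\subsection{}
For isometric linear parts, the spectral gap of the Bernoulli action takes over the role of Proposition~\ref{prop_affine}(i).

\begin{lemma}
\label{lemma_gap}
Let $\Lambda<\Gamma$ be non-amenable and let it act linearly on $L^0(X,V)$ through an orthogonal representation. If $sF_n-F_n$ tends to zero in measure (respectively, is tight) for all $s\in\Lambda$, then the same holds for $F_n(x)-F_n(y)$ on $X\times X$.
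\end{lemma}

\begin{proof}
Endow $V$ with the standard Gaussian measure. The unit vectors $\xi_n(x,w)=\exp(i\langle w,F_n(x)\rangle)$ of $L^2(X\times V)$ are asymptotically invariant. The representation on $L^2_0(X)\otimes L^2(V)$ is contained in a multiple of the regular one, so it has no almost invariant vectors. Hence the norm of the projection of $\xi_n$ to $L^2(V)$ tends to one. The square of this norm is
$$\int_{X\times X}\exp\big(-|F_n(x)-F_n(y)|^2/2\big)\,d\mu(x)\,d\mu(y).$$
This proves the first statement. The second follows by applying the first to $\epsi_nF_n$, for arbitrary $\epsi_n\to0$.
\end{proof}

\begin{prop}
\label{prop_twisted}
Let $\ro:\Gamma\to\GL(V)$ be an irreducible real representation whose image has Zariski-connected closure. Every cocycle $\Gamma\times X\to\Aff(V)$ with linear part $\ro$ becomes a homomorphism after conjugation by translations.
\end{prop}

\begin{proof}
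By Lemma~\ref{lemma_mixing}(ii), it is enough to achieve this on some infinite normal subgroup. By Clifford's theorem, $V$ is semi-simple under each factor. Write $f_\gamma$ for the image of the zero section under $\gamma$. For commuting $s,\gamma$, the affine action satisfies
\begin{equation}
\label{eq_B}
sf_\gamma-f_\gamma=\ro(\gamma)\,(f_s\circ\gamma^{-1}).
\end{equation}

\emph{Case~1: one factor, say $\Lambda$, preserves no probability measure on $\P(V)$.} Let $\Lambda'$ be the other factor. We show that $\Lambda'$ fixes a section, which suffices.

If $\ro(\Lambda')$ is bounded, then $\{f_\gamma\}_{\gamma\in\Lambda'}$ is tight by~\eqref{eq_B} and Proposition~\ref{prop_affine}(i). We conclude with Lemma~\ref{lemma_tight}.

Suppose that $\ro(\Lambda')$ is unbounded. The trace form is non-degenerate on the semi-simple algebra that it spans, so the traces of its elements are unbounded. Hence some $\gamma\in\Lambda'$ has an eigenvalue of modulus less than one. Let $p:V\to E$ be the spectral projection of $\ro(\gamma)$ for the open unit disc; it commutes with $\Lambda$. Consider the $E$-component of the affine action of $\Lambda\times\langle\gamma\rangle$. By~\eqref{eq_B}, a subsequence of the sections $pf_{\gamma^n}$ and of the constants $t_n=\log\|\ro(\gamma)^n|_E\|$ satisfies the hypotheses of Lemma~\ref{lemma_limit}(ii). Thus the $E$-component has a $\Lambda$-fixed section, by Proposition~\ref{prop_affine}(iii).

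The same applies to the conjugates of $p$ under $\ro(\Lambda')$. Their common kernel is $\Gamma$-invariant, hence zero. Finitely many of them therefore embed $V$ in some $V^m$, and this embedding has a $\Lambda$-equivariant left inverse. It follows that $\Lambda$ fixes a section of $V$. That section is unique, so $\Lambda'$ fixes it.

\smallskip

\emph{Case~2: each factor preserves a probability measure on $\P(V)$.} The Zariski closure of $\ro(\Gamma)$ is reductive. A non-compact simple factor of it would lie in the Zariski closure of some $\ro(\Gamma_i)$. Being normal, it would have no non-zero fixed vector. It would also preserve a measure on $\P(V)$, since stabilizers of such measures are algebraic~\cite[3.2.4]{Zimmer84}. By Lemma~\ref{lemma_linear}(ii), there is thus no such factor. The split centre acts by scalars. Therefore $\ro$ is the product of a character $\chi:\Gamma\to\R_{>0}$ and an orthogonal representation.

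Let $\Lambda_i=\Gamma_i\cap\ker\chi$. These groups are normal in $\Gamma$, and $\Lambda_1$ is non-amenable. The doubled cocycle $\hat b$ of Lemma~\ref{lemma_double} defines an affine action on $L^0(X\times X,V)$. The orbit of zero consists of the sections $\hat f_\gamma(x,y)=f_\gamma(x)-f_\gamma(y)$. By Lemma~\ref{lemma_double}, it suffices to find a fixed section of this action for an infinite $\Lambda_i$.

If $\Lambda_2$ is infinite, then $\{\hat f_\gamma\}_{\gamma\in\Lambda_2}$ is tight by~\eqref{eq_B} and Lemma~\ref{lemma_gap}. Lemma~\ref{lemma_tight} gives a $\Lambda_2$-fixed section.

If $\Lambda_2$ is finite, choose $\gamma\in\Gamma_2$ with $\chi(\gamma)<1$. By~\eqref{eq_B}, $sf_{\gamma^n}-f_{\gamma^n}\to0$ in measure for all $s\in\Lambda_1$. Lemma~\ref{lemma_gap}, applied to the differences $f_{\gamma^n}-f_{\gamma^m}$, shows that $\hat f_{\gamma^n}$ is a Cauchy sequence in measure. Its limit is fixed by $\Lambda_1$.
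\end{proof}

\subsection{}
For simple targets, the argument is that of~\cite{Monod06} almost unchanged.

\begin{lemma}
\label{lemma_simple}
Let $H$ be as in Theorem~\ref{thm_Zimmer}. Every Zariski-dense cocycle $\Gamma\times X\to H$ is rigid.
\end{lemma}

\begin{proof}
Let $L_i$ be the algebraic hull of the restriction to $\Gamma_i$. We claim that $L_i$ is normal in $H$. Let $\fhi:X\to H/L_i$ be a $\Gamma_i$-fixed section and let $\gamma\in\Gamma$. Then $\gamma\fhi$ is also $\Gamma_i$-fixed. By ergodicity, and since algebraic orbits are locally closed, $(\fhi,\gamma\fhi)$ ranges in a single orbit $H/(L_i\cap hL_ih^{-1})$. By minimality of $L_i$, the element $h$ normalizes $L_i$. Hence the image of $\fhi$ in $H/N_H(L_i)$ is $\Gamma$-fixed, and the claim follows from Zariski-density.

Thus each $L_i$ is trivial or equal to $H$. By Lemma~\ref{lemma_mixing}(ii), it suffices to show that one of them is trivial. Assume $L_1=H$ and let $Y$ be the symmetric space of $H$.

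We claim that the $\Gamma_1$-action on $L^0(X,Y)$ is not evanescent in measure. Otherwise, Lemma~\ref{lemma_limit}(i) gives an invariant measure on $X\times\p Y$, which projects to a multiple of $\mu$. Disintegrate it over the $H$-orbits of $\p Y$ and then over $X$. This gives a $\Gamma_1$-fixed section of the space of probability measures on $H/P$, for a proper parabolic subgroup $P$. The $H$-action on that space is smooth, with proper algebraic stabilizers~\cite[\S3.2]{Zimmer84}. The cocycle reduction lemma~\cite[5.2.11]{Zimmer84} then contradicts $L_1=H$.

Let $f$ be any section. For $s\in\Gamma_1$ and $\gamma\in\Gamma_2$ we have $d(s\gamma f,\gamma f)=d(sf,f)\circ\gamma^{-1}$. Hence the $\Gamma_2$-orbit of $f$ is tight. By Lemma~\ref{lemma_tight}, $L_2$ is compact, and so it is trivial.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{thm_Bernoulli} for $H$ real algebraic]
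By Lemma~\ref{lemma_mixing}(ii), we may replace $\Gamma$ by any normal subgroup of finite index of the form $\Gamma_1'\times\Gamma_2'$. Choose one for which the hull of the cocycle $\alpha$ is minimal, and replace $H$ by that hull. Then $H$ is Zariski-connected. Otherwise, Theorem~\ref{thm_Popa} for the finite group $H/H^0$ would give a further such subgroup with a smaller hull.

Write $H=M\ltimes U$ and use the notation of Section~\ref{sec_Levi}. Map $M$ to the product of the following groups: its non-compact adjoint simple quotients, the compact group $M/SD$, and $\R^d$, the last by absolute values of characters. This map has finite kernel, and its image has finite index. The image of $\alpha$ is rigid, by Lemma~\ref{lemma_simple}, Theorem~\ref{thm_Popa} and the observation following Lemma~\ref{lemma_mixing}. We may therefore assume that the $M$-component of $\alpha$ ranges in a countable group. By Theorem~\ref{thm_Popa} again, we may assume that it is a homomorphism. This homomorphism has Zariski-dense image in $M$.

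Choose a series $U=U_0>U_1>\dots>U_m=1$ of normal subgroups of $H$, such that each $U_j/U_{j+1}$ is an irreducible $M$-module on which $U$ acts trivially. Suppose that $\alpha$ is a homomorphism modulo $U_j$. Proposition~\ref{prop_twisted}, over $X\times X$, applies to the doubled cocycle with values in $U_j/U_{j+1}$. By Lemma~\ref{lemma_double}, we can make $\alpha$ a homomorphism modulo $U_{j+1}$. Induction on $j$ completes this case.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{thm_Bernoulli}]
Let $H$ be a Lie group with finitely many components. Let $R$ be its solvable radical and $\mathfrak q$ the Lie algebra of $H/R$. The map $H/R\to\Aut(\mathfrak q)$ has countable kernel, and its image has finite index in a real algebraic group. By the algebraic case, followed by Theorem~\ref{thm_Popa} for a countable target, we may assume that $\alpha$ is a homomorphism modulo $R$.

Take the closures of the derived subgroups of $R$ and refine this series by the maximal tori of its successive quotients. We obtain a finite series of closed normal subgroups of $H$. Each quotient $N$ is a vector group or a torus. In the second case $H$ acts on $N$ through a finite group $E$.

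We argue by induction along this series as before. The doubled cocycle, together with the $\Gamma$-action on $N$, defines a cocycle over $X\times X$. Its target is the algebraic group $\Aff(N)$ or the compact group $N\rtimes E$, so it is rigid. The linear part of the conjugating function intertwines two homomorphisms, and is therefore constant by Lemma~\ref{lemma_mixing}(i). We may thus take this function to be $N$-valued. Lemma~\ref{lemma_double} now provides the induction step.
\end{proof}

\end{document}
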